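\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{example}[thm]{Example}

\def\qed{{$\Box$}\medskip}
\def\demo{\noindent\emph{Proof.\ }}
\def\e{\varepsilon} \def\s{\sigma}
\def\H{{\mathcal H}} \def\B{{\mathcal B}} \def\Sol{{\mathcal S}}
\def\n#1{\Vert #1\Vert} \def\cb{\mathrm{cb}} \def\tr{\mathrm{tr}}

\begin{document}

\title{Similarity and Solvability for Fourier Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the locally compact groups $G$ for which every bounded
representation of the Fourier algebra $A(G)$ on a Hilbert space is similar
to a $*$-representation. They are precisely the virtually solvable groups.
For every other group, $A(G)$ has representations of norm arbitrarily close
to one that are not even completely bounded. This settles the question,
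raised by Lee, Samei and Spronk after work of Choi and Samei, of when
bounded representations of $A(G)$ are automatically completely bounded.

\vspace{3ex}
\noindent\emph{Subj. Class.}: Abstract harmonic analysis, operator algebras

\noindent\emph{MSC 2020}: Primary 43A30, 46L07. Secondary 20F16, 22D10, 47L30.

\noindent\emph{Keywords}: Fourier algebra, similarity problem, solvable group.
\end{abstract}

\section{Introduction}

M.~Day \cite{Day} and J.~Dixmier \cite{Dix} proved that every uniformly
bounded representation of an amenable group is similar to a unitary one.
The converse became known as Dixmier's problem (see \cite{Pi}); a solution
for discrete groups appears in the recent preprint \cite{OAI}. The dual
question, in which $L^1(G)$ is replaced by the Fourier algebra $A(G)$, was
taken up by M.~Brannan and E.~Samei \cite{BS}. They showed that if $G$ has
small invariant neighbourhoods, then every \emph{completely} bounded
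representation of $A(G)$ is similar to a $*$-representation. H.H.~Lee,
E.~Samei and N.~Spronk \cite{LSS} extended this to a class that contains
all amenable groups. Quantum group versions are studied in \cite{BDS,BY}.

Much less is known about representations that are merely bounded. If $G$
is virtually abelian, then $A(G)$ is a maximal operator space up to
isomorphism \cite{FW}, and boundedness implies complete boundedness for a
trivial reason. In the other direction, Y.~Choi and E.~Samei \cite{CS}
constructed bounded representations that are not completely bounded
whenever $G$ contains a non-abelian free group as a discrete subgroup. The
question of what happens between these extremes, in particular for amenable
groups, is raised in the introduction of \cite{LSS}. To our knowledge, it
had not been decided for any amenable group that is not virtually abelian.

In this paper we answer the question for all locally compact groups. Every
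bounded representation of $A(G)$ is completely bounded if, and only if,
every one is similar to a $*$-representation, and this happens if, and only
if, $G$ is virtually solvable (Theorem~\ref{thm:main}). Thus the dividing
line is neither amenability nor virtual commutativity. The Heisenberg
groups and the $ax+b$ group have the property, whereas $SU(2)$, the group
of finitary permutations of a countably infinite set, and all non-amenable
groups fail to have it.

One step of our proof uses an idea of E.~B\'edos, G.J.~Murphy and L.~Tuset
\cite{BMT}. They characterize co-amenability of a quantum group by the
existence of almost invariant vectors for its multiplicative unitary $W$,
and also by the existence of a bounded approximate unit in its convolution
algebra. They then turn the vectors into an invariant mean on the dual, and
into an averaging projection obtained by slicing $W^*(1\otimes x)W$
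\cite[Theorems 4.2, 4.7 and 4.8]{BMT}. For the function algebra of a
locally compact group such vectors always exist, and the same averaging
gives a lower bound for the completely bounded norm of a derivation of
$A(G)$ (Proposition~\ref{pro:average}). It gives no bound for the ordinary
norm, since it uses all the matrix coefficients of the regular
representation at once.

The problem can be viewed as deciding when this averaging can be imitated by
scalar functions. For a solvable group it can: we average over the
characters of the successive abelian quotients
(Theorem~\ref{thm:solvable}). For a group that is not virtually solvable we
construct long chains of conditional expectations such that multiplication
by any element of the unit ball of $A(G)$ is almost tridiagonal with
respect to the chain (Proposition~\ref{pro:towers}). The sum of the chain
then implements a derivation with small norm and large completely bounded
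norm. This construction relies on a uniform mean ergodic theorem, on
theorems of Jordan and Tits, and on A.~Thom's almost laws for unitary
groups \cite{Th}.

The paper is arranged as follows. Section~2 contains some elementary
operator theory. Section~3 collects what we need about Fourier algebras and
ends with a motivating example. The main theorem is proved in Section~4,
and Section~5 gives some of its consequences.

We use the following conventions. The algebra of bounded operators on a
Hilbert space $\H$ is denoted by $\B(\H)$, and inner products are linear in
the first variable. A \emph{representation} of a Banach algebra is a
bounded homomorphism into some $\B(\H)$; it need not be non-degenerate or
$*$-preserving. Representations $\pi$ and $S\pi(\cdot)S^{-1}$, with $S$
bounded and invertible, are \emph{similar}. The letters $\Gamma$ and
$\Lambda$ denote groups without topology, $\Gamma^{(k)}$ is the $k$-th
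derived subgroup of $\Gamma$, and $F_2$ is the free group of rank two. A
group is \emph{virtually solvable} if it has a solvable subgroup of finite
index.

\section{Operator algebra preliminaries}

Let $\s$ be a $*$-representation of a Banach $*$-algebra $A$ on $\H$. A
\emph{$\s$-derivation} is a bounded linear map $D\colon A\to\B(\H)$ such
that $D(ab)=D(a)\s(b)+\s(a)D(b)$. It is \emph{inner} if
$D(a)=T\s(a)-\s(a)T$ for some $T\in\B(\H)$. As is customary in similarity
problems \cite{Pi}, we associate to $D$ the representation
\begin{equation}\label{eq:triangular}
\pi_D(a)=\begin{pmatrix}\s(a)&D(a)\\0&\s(a)\end{pmatrix}
\end{equation}
on $\H\oplus\H$. Its norm is at most $\n\s+\n D$.

We need the Day--Dixmier theorem only for abelian groups. If $\theta$ is a
homomorphism from an abelian group to the invertible operators on $\H$, and
$\n{\theta(g)}\le c$ for all $g$, then there is an invertible $S$, with
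$\n S\n{S^{-1}}\le c^2$, such that every $S\theta(g)S^{-1}$ is unitary. The
next result is a well-known consequence.

\begin{pro}\label{pro:commutative}
Let $C$ be a commutative C*-algebra.

(1) If $\pi$ is a representation of $C$, then $S\pi(\cdot)S^{-1}$ is a
$*$-representation for some $S$ with $\n S\n{S^{-1}}\le(2\n\pi+1)^2$.

(2) If $\s$ is a $*$-representation of $C$, every $\s$-derivation is inner.
\end{pro}

\demo Adjoin a unit to $C$ and let $U$ be the unitary group of the
resulting algebra, which it spans. The unital extension of $\pi$ has norm
at most $2\n\pi+1$, and (1) follows on applying the Day--Dixmier theorem to
$U$. For (2), set $\s(1)=1$ and $D(1)=0$. The bounded function
$b(u)=D(u)\s(u)^*$ on $U$ satisfies $b(vu)=b(v)+\s(v)b(u)\s(v)^*$. If $T$
is its weak average with respect to an invariant mean on $U$, then
$T=b(v)+\s(v)T\s(v)^*$, that is, $D(v)=T\s(v)-\s(v)T$, for all
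$v\in U$.~\qed

An operator that is almost tridiagonal with respect to a chain of
projections almost commutes with their average. This device is familiar
from the construction of quasi-central approximate units. We use it in the
following form.

\begin{lem}\label{lem:nest}
Let $P_0\le P_1\le\dots\le P_l$ be projections on $\H$ and set
$T=P_0+\dots+P_l$. Suppose that $x\in\B(\H)$ satisfies
\[\n{(1-P_{k+1})xP_k}\le\e,\qquad \n{(1-P_{k+1})x^*P_k}\le\e
\qquad(0\le k<l).\]
Then $\n{Tx-xT}\le2\n x+(l+1)(l+2)\e$.
\end{lem}

\demo Set $Q_0=P_0$, $Q_k=P_k-P_{k-1}$ for $1\le k\le l$, and
$Q_{l+1}=1-P_l$. Then $T=\sum_k(l+1-k)Q_k$. For $|r|\le l+1$ let
$x_r=\sum_{j-k=r}Q_jxQ_k$, so that $Tx-xT=-\sum_r rx_r$. The summands of
$x_r$ have mutually orthogonal initial spaces and mutually orthogonal
ranges, so $\n{x_r}=\max_{j-k=r}\n{Q_jxQ_k}$. This is at most $\n x$ for
$r=\pm1$, and by hypothesis it is at most $\e$ for $|r|\ge2$. Summing over
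$r$ gives the estimate.~\qed

\section{Fourier algebras}

General references for this section are \cite{Ey,KL,ER}.

Let $G$ be a locally compact group. The Fourier--Stieltjes algebra $B(G)$
consists of the functions $u(g)=(\rho(g)\xi,\eta)$, where $\rho$ is a
continuous unitary representation of $G$. The norm $\n u$ is the minimum of
$\n\xi\n\eta$ over all such expressions. It dominates the uniform norm
$\n u_\infty$, it is preserved by translation and by complex conjugation,
and it does not increase when $u$ is restricted to a subgroup or when $G$
is given the discrete topology. We write $B(\Gamma)$ for the
Fourier--Stieltjes algebra of $\Gamma$ as a discrete group.

The Fourier algebra $A(G)$ is the closed ideal of $B(G)$ formed by the
coefficients of the left regular representation $\lambda$. Its involution
is complex conjugation. It is a regular Banach algebra with spectrum $G$,
and it is dense in $C_0(G)$. We shall use three standard facts.

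\smallskip
(F1) If $G$ is amenable, then $A(G)$ has an approximate unit of norm at
most one (H.~Leptin \cite{Le}).

(F2) If $N$ is a closed subgroup, restriction to $N$ induces an isometric
isomorphism of $A(G)/\{u\mid u|_N=0\}$ onto $A(N)$ (C.~Herz \cite{He}). If
$N$ is open, extension by zero is an isometry from $A(N)$ into $A(G)$
\cite{Ey}.

(F3) If $N$ is a closed subgroup, every $u\in A(G)$ that vanishes on $N$ is
a norm limit of elements of $A(G)$ with compact support disjoint from $N$
(M.~Takesaki and N.~Tatsuuma \cite{TT}; see also \cite{KL}).
\smallskip

As the predual of the von Neumann algebra generated by $\lambda$, the
algebra $A(G)$ is an operator space. If $F\subseteq G$ is finite and $x_g$
$(g\in F)$ are operators, the map $u\mapsto\sum_g u(g)x_g$ has completely
bounded norm $\n{\sum_g\lambda(g)\otimes x_g}$. The inclusion of $A(G)$ in
$C_0(G)$ is completely contractive, and every $*$-representation of $A(G)$
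extends to $C_0(G)$. Hence, $*$-representations, the representations
similar to them, and inner derivations are all completely bounded.

The following proposition adapts the averaging argument of
\cite[Theorems 4.7 and 4.8]{BMT}. Since only finitely many group elements
occur, a single vector can take the place of the net used there.

\begin{pro}\label{pro:average}
Let $F\subseteq G$ be finite, and let $p_g$ $(g\in F)$ be mutually
orthogonal projections on $\H$ with sum $1$. Set
\[\s(u)=\sum_{g\in F}u(g)p_g,\qquad E(x)=\sum_{g\in F}p_gxp_g,\]
for $u\in A(G)$ and $x\in\B(\H)$. If $T\in\B(\H)$ and
$D(u)=T\s(u)-\s(u)T$, then $\n D_\cb\ge\n{T-E(T)}$.
\end{pro}

\demo The operator $V=\sum_g\lambda(g)\otimes p_g$ is unitary, and
\[\n D_\cb=\n{(1\otimes T)V-V(1\otimes T)}=\n{V^*(1\otimes T)V-1\otimes T}.\]
Choose a unit vector $v\in L^2(G)$ supported so near the identity that the
vectors $\lambda(g)v$ $(g\in F)$ are orthogonal, and let $\omega_v$ be the
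corresponding vector state. Then
\[(\omega_v\otimes\iota)(V^*(1\otimes T)V)
=\sum_{g,h}(\lambda(h)v,\lambda(g)v)\,p_gTp_h=E(T).\]
The slice map $\omega_v\otimes\iota$ is contractive and sends $1\otimes T$
to $T$, so the result follows.~\qed

\begin{example}\label{ex:quasirandom}\rm
Let $G$ be a non-trivial finite group whose non-trivial irreducible
representations all have dimension at least $d$. These are the quasirandom
groups of W.T.~Gowers \cite{Go}. Let $\s$ be the representation of $A(G)$
by multiplication on $L^2(G)$, taken with normalized Haar measure. Let $P$
be the projection onto the constants, and set $D(u)=P\s(u)-\s(u)P$.

If $m$ is the mean of $u$, the Schur orthogonality relations give
$\n{u-m}_2\le d^{-1/2}\n u$. Since $D(u)=D(u-m)$, it follows that
$\n D\le2d^{-1/2}$. On the other hand, $E(P)=|G|^{-1}1$, so
$\n D_\cb\ge1/2$ by Proposition~\ref{pro:average}. As $d$ can be
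arbitrarily large, there is no comparison between the two norms that is
uniform over finite groups.

A general group need not have any quasirandom subgroups. We shall therefore
replace the single projection $P$ by a chain of projections, each of which
behaves quasirandomly relative to the next.~\qed
\end{example}

\section{Similarity and solvability}

For $n\ge1$, let $\Sol_n$ be the class of groups having a solvable subgroup
of index at most $n$ and derived length at most $n$. The union of these
classes is the class of virtually solvable groups. We begin with the
positive half of the main theorem.

\begin{thm}\label{thm:solvable}
Let $G$ be a locally compact group in $\Sol_n$, let $c\ge1$, and let $\pi$
be a representation of $A(G)$ with $\n\pi\le c$. Then
\[\n{\pi(u)}\le n\,c^{3^{n+1}}\n u_\infty\qquad(u\in A(G)).\]
\end{thm}

\demo Suppose first that $G$ is solvable, of derived length at most $a$. We
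show by induction on $a$ that $\n{\pi(u)}\le c^{\alpha(a)}\n u_\infty$,
where $\alpha(a)=3^{a+1}-2$. This is clear for $a=0$. Let $a\ge1$ and let
$N$ be the closure of $G^{(1)}$. Then $N$ has derived length at most $a-1$
and $G/N$ is abelian.

Since $G$ is amenable, (F1) provides an approximate unit $(a_i)$ of norm at
most one. Let $\H_0$ be the closed linear span of $\pi(A(G))\H$. For
$v\in B(G)$, the net $\pi(va_i)|_{\H_0}$ is bounded by $c\n v$, and
$\pi(va_i)\pi(u)\xi\to\pi(vu)\xi$ for $u\in A(G)$ and $\xi\in\H$. Its
strong limit $\tilde\pi(v)$ therefore exists, and $\tilde\pi$ is a unital
representation of $B(G)$ on $\H_0$ of norm at most $c$. For $u\in A(G)$ we
have $\tilde\pi(u)=\pi(u)|_{\H_0}$ and $\pi(u)=\lim\pi(u)\pi(a_i)$, so
\begin{equation}\label{eq:essential}
\n{\pi(u)}\le c\n{\tilde\pi(u)}.
\end{equation}

Let $X$ be the dual group of $G/N$, regarded as a group of elements of norm
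one in $B(G)$. By the Day--Dixmier theorem, there is an $S$ with
$\n S\n{S^{-1}}\le c^2$ such that $\tau_0=S\tilde\pi(\cdot)S^{-1}$ maps $X$
to unitaries. Note that $\n{\tau_0}\le c^3$. Let $C$ be the C*-algebra
generated by $\tau_0(B(G))$. A unitary that commutes with an operator also
commutes with its adjoint, so $\tau_0(X)$ lies in the centre of $C$.

Let $\theta$ be an irreducible $*$-representation of $C$ and set
$\tau=\theta\tau_0$. We claim that
\begin{equation}\label{eq:fibre}
\n{\tau(u)}\le c^{3\alpha(a-1)}\n u_\infty\qquad(u\in A(G)).
\end{equation}
We may suppose that $\tau$ does not vanish on $A(G)$. By Schur's lemma,
$\tau(\chi)=\omega(\chi)1$ for all $\chi\in X$, where $\omega$ is a
character of the abstract group $X$. If $u=(\lambda(\cdot)\xi,\eta)$, then
$\chi u=(\lambda(\cdot)\bar\chi\xi,\bar\chi\eta)$, so $\chi\mapsto\chi u$
is continuous from $X$ to $A(G)$. Since $\tau(\chi u)=\omega(\chi)\tau(u)$,
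it follows that $\omega$ is continuous. By Pontryagin duality, there is an
$x\in G$ such that $\omega(\chi)=\chi(x)$ for all $\chi\in X$.

Every $v\in A(G/N)$, viewed as a function on $G$, has the form
$\int_Xf(\chi)\chi\,d\chi$ with $f\in L^1(X)$. Then
$vu=\int_Xf(\chi)\chi u\,d\chi$ as a Bochner integral in $A(G)$, and hence
$\tau(vu)=v(x)\tau(u)$. If $u$ has compact support disjoint from $xN$, we
can choose $v$ equal to $1$ on this support and to $0$ on $xN$. Thus
$\tau(u)=0$. By (F3) and translation, $\tau$ annihilates every $u\in A(G)$
that vanishes on $xN$. By (F2), there is a representation $\tau'$ of
$A(N)$, of norm at most $c^3$, such that $\tau(u)=\tau'(u(x\,\cdot)|_N)$.
The induction hypothesis now gives (\ref{eq:fibre}).

Taking the supremum over $\theta$, we obtain the same bound for $\tau_0$.
Together with (\ref{eq:essential}), this gives
$\n{\pi(u)}\le c^{3+3\alpha(a-1)}\n u_\infty$. Since
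$3+3\alpha(a-1)\le\alpha(a)$, the induction is complete.

Finally, let $G\in\Sol_n$. Taking a closure, we find a closed subgroup $K$
of index and derived length at most $n$. This subgroup is open. By (F2),
the elements of $A(G)$ supported in a left coset of $K$ form an algebra
isometrically isomorphic to $A(K)$, and each $u\in A(G)$ is the sum of its
restrictions to the cosets. Applying the solvable case to each of these at
most $n$ terms proves the theorem.~\qed

We turn to the converse, which is a statement about abstract groups. The
mean of $|u|^2$, for $u\in B(\Gamma)$, is classically known to depend only
on the finite-dimensional part of the underlying representation. The next
lemma is a version of this fact that is uniform in $u$. It takes the place
of the orthogonality relations in Example~\ref{ex:quasirandom}.

\begin{lem}\label{lem:ergodic}
Let $\Gamma$ be a finitely generated group, let $\nu$ be a finitely
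supported probability measure on $\Gamma$, and let $\kappa>0$. Suppose that
\[\sum_t\nu(t)\n{\rho(t)-1}^2\le\kappa\dim\rho\]
for every finite-dimensional irreducible unitary representation $\rho$ of
$\Gamma$. Then there is a finitely supported probability measure $\mu$ on
$\Gamma$ such that
\[\sum_{s,t}\mu(s)\nu(t)|u(st)-u(s)|^2\le3\sqrt\kappa\,\n u^2
\qquad(u\in B(\Gamma)).\]
\end{lem}

\demo Let $\mu_0$ be the uniform measure on a finite symmetric generating
set containing the identity. Let $\rho$ be any unitary representation of
$\Gamma$ and $\xi$ a unit vector. Set $\xi_t=\rho(t)\xi-\xi$, and consider
the positive finite-rank operator
\[R=\sum_t\nu(t)(\,\cdot\,,\xi_t)\xi_t.\]
Its trace is at most $4$. The map
$\Phi(x)=\sum_s\mu_0(s)\rho(s)x\rho(s)^*$ is a self-adjoint contraction on
the Hilbert--Schmidt operators. Its spectrum does not contain $-1$, since
$\mu_0$ charges the identity, and its fixed points are the
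Hilbert--Schmidt operators commuting with $\rho$. Hence, $\Phi^k(R)$
converges to the orthogonal projection $R_\infty$ of $R$ onto the space of
fixed points. The operator $R_\infty$ is positive and compact, and the
Hilbert--Schmidt norms $\n{\Phi^k(R)}_2$ decrease to $\n{R_\infty}_2$.

We claim that $\n{R_\infty}\le\kappa$. If $R_\infty\ne0$, its top
eigenspace is finite-dimensional and $\rho$-invariant. Let $q$ be the
projection onto an irreducible subspace of it. Since $q$ is fixed by
$\Phi$, the hypothesis gives
\[\n{R_\infty}\tr(q)=\tr(qR_\infty)=\tr(qR)
=\sum_t\nu(t)\n{(\rho(t)-1)q\xi}^2\le\kappa\,\tr(q).\]
This proves the claim. It follows that
$\n{R_\infty}_2^2=\tr(R_\infty R)\le4\kappa$.

Now observe that
\[\n{\Phi^k(R)}_2^2=\sum_{s,t,t'}\mu_0^{*2k}(s)\nu(t)\nu(t')
|(\rho(s)\xi_t,\xi_{t'})|^2\]
depends only on finitely many values of the positive-definite function
$\varphi=(\rho(\cdot)\xi,\xi)$, and depends on them continuously. Denote it
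by $f_k(\varphi)$. The normalized positive-definite functions form a
compact space under pointwise convergence, and the open sets
$\{f_k<9\kappa\}$ increase with $k$ and cover this space. Hence there is
one $k$ such that $\n{\Phi^k(R)}_2\le3\sqrt\kappa$ for all $\rho$ and
$\xi$.

Set $\mu=\mu_0^{*k}$. If $\n u=1$, write $u=(\rho(\cdot)\xi,\eta)$ with
unit vectors $\xi$ and $\eta$. The sum in the statement is then
$(\Phi^k(R)\eta,\eta)$, which is at most $3\sqrt\kappa$.~\qed

Let $\Omega$ be a finite probability space and $w\colon\Omega\to\Gamma$ a
map. For a function $u$ on $\Gamma$, let $\s(u)$ be the operator of
multiplication by $u\circ w$ on $L^2(\Omega)$. Let $p_g$ be multiplication
by the indicator function of $w^{-1}(g)$, and set $E(x)=\sum_gp_gxp_g$, as
in Proposition~\ref{pro:average}. Write $\mathbf1$ for the constant
function $1$, a unit vector of $L^2(\Omega)$.

By an \emph{$(l,\e)$-tower} in $\Gamma$ we mean such a pair $(\Omega,w)$
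together with projections $P_0\le\dots\le P_l$ on $L^2(\Omega)$, where
$P_0$ is the projection onto the constants and the following conditions
hold:

\smallskip
(T1) $\n{(1-P_{k+1})\s(u)P_k}\le\e\n u$, for all $u\in B(\Gamma)$ and
$0\le k<l$;

(T2) $(E(P_l)\mathbf1,\mathbf1)\le1/2$.
\smallskip

A tower in a subgroup of $\Gamma$ is a tower in $\Gamma$. Every non-trivial
group contains a $(0,\e)$-tower: take for $\Omega$ two distinct elements,
each of mass $1/2$, and for $w$ the inclusion. Towers can be stacked,
provided that they are almost invisible to representations of small
dimension.

\begin{lem}\label{lem:stack}
Let $\e>0$, set $\kappa=\e^4/9$, and let $d\ge4/\kappa$ be an integer. Let
$(\Omega_i,w_i,(P^i_k)_k)$, $1\le i\le m$, be $(l,\e)$-towers in a finitely
generated group $\Gamma$, and let $\nu$ be the average of the distributions
of $w_1,\dots,w_m$. Suppose that
\begin{equation}\label{eq:invisible}
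\sum_t\nu(t)\n{\rho(t)-1}^2\le\kappa
\end{equation}
for every unitary representation $\rho$ of $\Gamma$ of dimension at most
$d$. Then $\Gamma$ contains an $(l+1,\e)$-tower.
\end{lem}

\demo If $\dim\rho>d$, the left side of (\ref{eq:invisible}) is at most
$4\le\kappa\dim\rho$. Hence, Lemma~\ref{lem:ergodic} applies and provides a
measure $\mu$. Note that $3\sqrt\kappa=\e^2$.

Let $\Omega$ be the disjoint union of blocks $\{(s,i)\}\times\Omega_i$,
where $s$ runs over the support of $\mu$ and $1\le i\le m$. Give the block
$(s,i)$ the measure of $\Omega_i$ multiplied by $\mu(s)/m$, and set
$w(s,i,y)=s\,w_i(y)$. Let $P_0$ be the projection onto the constants. For
$1\le k\le l+1$, let $P_k$ act as $P^i_{k-1}$ on the block $(s,i)$. Thus
$P_1$ is the projection onto the functions that are constant on each block,
and $P_0\le P_1\le\dots\le P_{l+1}$.

On the block $(s,i)$, the operator $\s(u)$ is the operator that the $i$-th
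tower associates to the translate $u(s\,\cdot)$. This translate has the
same norm as $u$, so (T1) holds for $k\ge1$. For $k=0$, the norm in (T1) is
the distance in $L^2(\Omega)$ from $u\circ w$ to the range of $P_1$.
Comparing $u\circ w$ with the function $(s,i,y)\mapsto u(s)$, we obtain
\[\n{(1-P_1)\s(u)P_0}^2\le\sum_{s,t}\mu(s)\nu(t)|u(st)-u(s)|^2
\le\e^2\n u^2.\]
Finally, the level sets of $w$ in the block $(s,i)$ are those of $w_i$.
Hence, $(E(P_{l+1})\mathbf1,\mathbf1)$ is a weighted average of the
corresponding numbers for the given towers, and (T2) holds.~\qed

To apply this lemma repeatedly we need some group theory. The next two
lemmas are standard, and we include the short proofs.

\begin{lem}\label{lem:classes}
(1) The class $\Sol_n$ is closed under passing to subgroups and quotients.

(2) A group belongs to $\Sol_n$ if all its finitely generated subgroups do.

(3) For each $n$ there is an $n^*$ such that $\Gamma\in\Sol_{n^*}$ whenever
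$\Gamma$ has a normal subgroup $K$ with $K\in\Sol_n$ and
$\Gamma/K\in\Sol_n$.
\end{lem}

\demo Assertion (1) is clear. For (2), let $\Lambda$ run over the finitely
generated subgroups of $\Gamma$. The subgroups of $\Lambda$ of index and
derived length at most $n$ form a finite non-empty set, and these sets form
an inverse system under intersection. The union of a compatible family is a
subgroup of $\Gamma$ of index and derived length at most $n$.

For (3), note that $K$ has a normal solvable subgroup of index at most $n!$
and derived length at most $n$. So it has a largest normal solvable
subgroup $R$, of index at most $n!$ and derived length at most $n+n!$. This
subgroup is normal in $\Gamma$. The kernel $C$ of the action of $\Gamma$ on
$K/R$ by conjugation has index at most $(n!)!$. Let $L$ be the intersection
of $C$ with the preimage of a subgroup of $\Gamma/K$ of index and derived
length at most $n$. Then $L$ has index at most $n\cdot(n!)!$, while
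$L^{(n)}\subseteq K\cap C$ and hence $L^{(n+1)}\subseteq R$.~\qed

\begin{lem}\label{lem:jordan}
For each $d$ there is an integer $J=J(d)$ with the following property. If
$\Gamma$ does not contain $F_2$, and $\rho$ is a unitary representation of
$\Gamma$ of dimension at most $d$, then $\rho(\Gamma)$ has an abelian
normal subgroup of index at most $J$.
\end{lem}

\demo Free subgroups of a quotient lift, so $\rho(\Gamma)$ does not contain
$F_2$. By the theorem of Tits \cite{Ti}, a linear group in characteristic
zero that does not contain $F_2$ is virtually solvable. Hence, the identity
component $K_0$ of the closure $K$ of $\rho(\Gamma)$ is a torus. A compact
Lie group has a finite subgroup meeting every component
\cite[Lemme 5.11]{BoS}, so $K=K_0F$ with $F$ finite. By Jordan's theorem,
$F$ has an abelian subgroup of index at most a constant $J_0(d)$. This
subgroup permutes the weight spaces of $K_0$, of which there are at most
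$d$, and the kernel $F_1$ of the permutation action commutes with $K_0$.
Thus $K_0F_1$ is abelian and of index at most $d!\,J_0(d)$ in $K$. Its
normal core, intersected with $\rho(\Gamma)$, has the required property for
$J=(d!\,J_0(d))!$.~\qed

\begin{lem}\label{lem:subgroups}
Given positive integers $d$, $m$ and $n$, there is an $n'$ with the
following property. Let $\Gamma\notin\Sol_{n'}$ be a finitely generated
group that does not contain $F_2$. Then $\Gamma$ has subgroups
$K_1,\dots,K_m\notin\Sol_n$, not necessarily distinct, such that each
unitary representation of $\Gamma$ of dimension at most $d$ is trivial on
$K_i$ for all but at most $J(d)$ indices $i$.
\end{lem}

\demo Let $\Gamma$ be finitely generated and not contain $F_2$, and write
$J=J(d)$. For each unitary representation $\rho$ of dimension at most $d$,
choose a normal subgroup $N_\rho$ of index at most $J$ with $\rho(N_\rho)$
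abelian. Let $N$ be the intersection of all the normal subgroups of
$\Gamma$ of index at most $J$. There are only finitely many of these, so
$\Gamma/N$ embeds in a finite product of groups of order at most $J$. Its
composition factors therefore have order at most $J$, and its solvable
subgroups have derived length at most $J$.

Let $R/N$ be the largest normal solvable subgroup of $\Gamma/N$. The finite
group $\Gamma/R$ has no non-trivial normal solvable subgroup. Hence its
socle $\Sigma$ is a product $\Sigma_1\times\dots\times\Sigma_r$ of
non-abelian simple groups (possibly with $r=0$), and $\Gamma/R$ acts
faithfully on $\Sigma$ by conjugation \cite[Section 3.3]{Ro}. In
particular, $|\Gamma/R|\le(J^r)!$. We distinguish three cases.

Suppose first that $N^{(1)}\notin\Sol_n$. Since $N\subseteq N_\rho$, every
$\rho$ as above is trivial on $N^{(1)}$, and we may take $K_i=N^{(1)}$ for
all $i$.

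Suppose next that $r\ge mn$. Choose disjoint subsets $I_1,\dots,I_m$ of
$\{1,\dots,r\}$, each with $n$ elements. Let $L_i$ be the preimage in
$\Gamma$ of $\prod_{j\in I_i}\Sigma_j$, and set $K_i=L_i^{(J+1)}$. This
product is perfect, so $K_i$ maps onto it. A solvable subgroup of the
product projects to a proper subgroup of each factor, and so has index at
least $2^n>n$. Hence, $K_i\notin\Sol_n$.

Now fix $\rho$ and consider the quotient map $\Gamma/R\to\Gamma/RN_\rho$.
Its kernel meets $\Sigma$ in a normal subgroup, which must be the product
of some of the $\Sigma_j$. Its image has order at most $J$, so at most $J$
of the $\Sigma_j$ are not contained in the kernel. Consequently,
$L_i\subseteq RN_\rho$ for all but at most $J$ indices $i$. The group
$RN_\rho/N_\rho$ is solvable of order at most $J$. For these indices we
therefore have $L_i^{(J)}\subseteq N_\rho$, and hence $\rho(K_i)=\{1\}$.

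In the remaining case, $N^{(1)}\in\Sol_n$ and $r<mn$. The subgroup
$R/N^{(1)}$ of $\Gamma/N^{(1)}$ then has derived length at most $J+1$ and
index at most $(J^{mn})!$. By Lemma~\ref{lem:classes}(3), $\Gamma$ belongs
to $\Sol_{n'}$ for an $n'$ depending only on $d$, $m$ and $n$. With this
choice of $n'$, the hypothesis of the lemma excludes the last case.~\qed

Groups that contain $F_2$ need a separate argument. The construction of
\cite{CS} does not suffice, since the free subgroup may not be discrete in
$G$. We use instead the following theorem of Thom \cite{Th}: \emph{for
every $d$ and every $\delta>0$ there is an element $z\ne1$ of $F_2$ such
that $\n{\rho(z)-1}\le\delta$ for all homomorphisms
$\rho\colon F_2\to U(d)$.} Adding trivial summands, we see that the same
$z$ serves for all dimensions up to $d$.

\begin{pro}\label{pro:towers}
For every $l\ge0$ and $\e>0$ there is an $n$ such that every group not in
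$\Sol_n$ contains an $(l,\e)$-tower.
\end{pro}

\demo Fix $\e$, and let $\kappa$ and $d$ be as in Lemma~\ref{lem:stack}.

We first show that $F_2$ contains an $(l,\e)$-tower for every $l$. This is
true for $l=0$. Suppose we have such a tower, and let the values of its map
$w$ have word length at most $L$, where $L\ge1$. Choose $z$ by Thom's
theorem, with $\delta=\sqrt\kappa/L$. Since $F_2$ has no non-trivial
abelian normal subgroup, some conjugate $z'$ of $z$ does not commute with
$z$. Then $z$ and $z'$ freely generate a copy of $F_2$. Transport the tower
to this copy by sending the generators to $z$ and $z'$. If
$\dim\rho\le d$, then both $\rho(z)$ and $\rho(z')$ are within $\delta$ of
$1$, so $\n{\rho(t)-1}\le L\delta=\sqrt\kappa$ for every value $t$ of the
transported map. Lemma~\ref{lem:stack}, with $m=1$, gives an
$(l+1,\e)$-tower in $F_2$.

It remains to treat groups that do not contain $F_2$, and we again use
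induction on $l$. For $l=0$ we may take $n=1$. Suppose that $n$ works for
$l$. Choose $m\ge4J(d)/\kappa$, and let $n'$ be given by
Lemma~\ref{lem:subgroups}. By Lemma~\ref{lem:classes}(2), a group that is
not in $\Sol_{n'}$ and does not contain $F_2$ has a finitely generated
subgroup $\Gamma$ with the same two properties. Each of the subgroups $K_i$
of $\Gamma$ provided by Lemma~\ref{lem:subgroups} contains an
$(l,\e)$-tower, by the induction hypothesis. For these $m$ towers, the left
side of (\ref{eq:invisible}) is at most $4J(d)/m\le\kappa$. By
Lemma~\ref{lem:stack}, $\Gamma$ contains an $(l+1,\e)$-tower.~\qed

\begin{pro}\label{pro:derivations}
For every $l\ge0$ there is an $n$ with the following property. If
$G\notin\Sol_n$ is a locally compact group, then $A(G)$ has a
finite-dimensional $*$-representation $\s$, given by evaluation at finitely
many points, and a $\s$-derivation $D$ such that
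\[\n D\le3\qquad\mbox{and}\qquad\n D_\cb\ge(l+1)/2.\]
\end{pro}

\demo Let $\e=1/((l+1)(l+2))$ and take $n$ from
Proposition~\ref{pro:towers}. Choose an $(l,\e)$-tower in the abstract
group $G$, and set $T=P_0+\dots+P_l$ and $D(u)=T\s(u)-\s(u)T$. Forgetting
the topology of $G$ does not increase the norm of $u\in A(G)$, so (T1)
applies to both $\s(u)$ and $\s(u)^*=\s(\bar u)$. Lemma~\ref{lem:nest} then
gives $\n{D(u)}\le3\n u$.

On the other hand, $(T\mathbf1,\mathbf1)=l+1$. Since $E(P_k)\le E(P_l)$ for
all $k$, Condition (T2) gives $(E(T)\mathbf1,\mathbf1)\le(l+1)/2$. Hence,
$\n D_\cb\ge\n{T-E(T)}\ge(l+1)/2$, by Proposition~\ref{pro:average}.~\qed

We can now prove the main result.

\begin{thm}\label{thm:main}
For a locally compact group $G$, the following conditions are equivalent:

(1) $G$ is virtually solvable;

(2) Every representation of $A(G)$ is bounded for the uniform norm;

(3) Every representation of $A(G)$ is similar to a $*$-representation;

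(4) Every representation of $A(G)$ is completely bounded;

(5) There is a $c>1$ such that every non-degenerate representation of
$A(G)$ of norm at most $c$ on a separable Hilbert space is completely
bounded;

(6) For every $*$-representation $\s$ of $A(G)$, every $\s$-derivation is
inner.
\end{thm}

\demo Condition (1) implies (2) by Theorem~\ref{thm:solvable}. If (2)
holds, every representation extends to $C_0(G)$, and (3) follows from
Proposition~\ref{pro:commutative}(1). The implications
(3)~$\Rightarrow$~(4)~$\Rightarrow$~(5) are clear. Also, if (2) holds and
$D$ is a $\s$-derivation, then applying (2) to the representation
(\ref{eq:triangular}) shows that $D$ extends to a derivation of $C_0(G)$.
So (6) follows from Proposition~\ref{pro:commutative}(2).

Suppose now that $G$ is not virtually solvable. We show that (5) and (6)
both fail. Since $G$ belongs to no $\Sol_n$,
Proposition~\ref{pro:derivations} provides $\s_l$ and $D_l$ for every $l$.
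Set $\s=\bigoplus_l\s_l$ and $D=\bigoplus_lD_l$. Then $D$ is a
$\s$-derivation of norm at most $3$ that is not completely bounded. In
particular, it is not inner, and (6) fails.

For $t>0$, the representation $\pi_{tD}$ acts on a separable Hilbert space
and has norm at most $1+3t$. It is not completely bounded, because $tD$ is
one of its corners. It is the direct sum of the representations
$\pi_{tD_l}$, each of which sends a function equal to $1$ on the relevant
finite set to the identity operator. So it is non-degenerate. As $t$ is
arbitrary, (5) fails.~\qed

One cannot allow $c=1$ in Condition (5). If $G$ is discrete, a contractive
representation sends the point masses to contractive idempotents, which are
self-adjoint, and it is therefore a $*$-representation.

A connected group satisfies the conditions of the theorem precisely when it
is solvable. In particular, they fail for every non-abelian compact
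connected group. Among amenable discrete groups, they hold for the
lamplighter group $(\mathbf Z/2\mathbf Z)\wr\mathbf Z$ and fail for an
infinite direct sum of copies of the alternating group $A_5$. They also
fail for every non-amenable group, whether or not it contains $F_2$.

\section{Solvability and operator algebra quotients}

The constants in the preceding section depend on the group only through the
classes $\Sol_n$. We therefore have a uniform version of the main theorem,
which is of interest even for finite groups.

\begin{thm}
Let $\mathcal G$ be a class of locally compact groups and let $c>1$. The
numbers $\n\pi_\cb$, where $G\in\mathcal G$ and $\pi$ is a representation
of $A(G)$ of norm at most $c$, have a finite upper bound if, and only if,
$\mathcal G\subseteq\Sol_n$ for some $n$.
\end{thm}

\demo If $\mathcal G\subseteq\Sol_n$, then Theorem~\ref{thm:solvable} and
Proposition~\ref{pro:commutative}(1) give
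$\n\pi_\cb\le(2nc^{3^{n+1}}+1)^2$. If there is no such $n$, then for each
$l$ some group in $\mathcal G$ admits a derivation $D$ as in
Proposition~\ref{pro:derivations}. With $t=(c-1)/3$, we have
$\n{\pi_{tD}}\le c$ and $\n{\pi_{tD}}_\cb\ge t(l+1)/2$.~\qed

Finally, we consider the operator algebras that arise from $A(G)$. For a
closed subset $Z$ of $G$, let $A_G(Z)$ be the algebra of restrictions to
$Z$ of the elements of $A(G)$, with the quotient norm. Choi and Samei
\cite{CS} asked when such an algebra is completely isomorphic to an
operator algebra. For virtually solvable groups, we can answer the
corresponding question for Banach algebra isomorphisms.

\begin{thm}
A locally compact group $G$ is virtually solvable if, and only if, the norm
closure of the range of every representation of $A(G)$ is isomorphic, as a
Banach algebra, to a C*-algebra. In this case, $A_G(Z)$ is isomorphic to a
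closed subalgebra of some $\B(\H)$ if, and only if, $A_G(Z)=C_0(Z)$.
\end{thm}

\demo The forward implication follows from Condition (3) of
Theorem~\ref{thm:main}. Conversely, suppose that the closure of $\pi(A(G))$
is isomorphic to a C*-algebra. This algebra is commutative, so its norm is
equivalent to its spectral radius. The spectral radius of $\pi(u)$ is at
most that of $u$, which is $\n u_\infty$. If this applies to every $\pi$,
then Condition (2) of Theorem~\ref{thm:main} holds, and $G$ is virtually
solvable.

Now let $G$ be virtually solvable, and suppose that $A_G(Z)$ is isomorphic
to a closed subalgebra of $\B(\H)$. This subalgebra is the range of a
representation of $A(G)$, so $A_G(Z)$ is isomorphic to a commutative
C*-algebra. Its norm is therefore equivalent to its spectral radius, which
is the uniform norm on $Z$. Thus $A_G(Z)$ is both closed and dense in
$C_0(Z)$. The converse follows from the open mapping theorem.~\qed

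\end{document}
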